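\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\PG{\mathbf{PG}}
\def\GF{\mathrm{GF}}
\def\Tr{\mathrm{Tr}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cQ{\mathcal{Q}}
\def\cA{\mathcal{A}}
\def\prf{\noindent{\em Proof}\quad}
\def\eop{\hspace*{\fill}$\blacksquare$\medskip}

\title[The ovoids of $\PG(3,q)$, $q$ even]{\bf The ovoids of $\PG(3,q)$, $q$ even \\ Quadrics, polarities and good eggs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every ovoid of $\PG(3,q)$, $q$ even, is an elliptic quadric or a Tits ovoid. This was known for $q\le 64$. As applications we obtain all inversive planes of even order, all generalized quadrangles of order $(s,s^2)$ with a $3$-regular point, and all good eggs in even characteristic, whatever the size of the kernel.
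\end{abstract}

\maketitle

\section{Introduction}

In 1955 Barlotti \cite{Ba} and Panella \cite{Pa} showed that for $q$ odd every ovoid of $\PG(3,q)$ is an elliptic quadric. For $q$ even this is false. Segre \cite{Se59} found another ovoid in $\PG(3,8)$, and in 1962 Tits \cite{Ti} constructed one for each $q=2^{2e+1}$, $e\ge1$, from a polarity of the generalized quadrangle $W(q)$. No further ovoid has been found since. That there is none was proved for $q=4$ by Barlotti \cite{Ba}, for $q=8$ by Fellegara \cite{Fe}, for $q=16$ by O'Keefe and Penttila \cite{OP}, for $q=32$ by O'Keefe, Penttila and Royle \cite{OPR}, and for $q=64$ by Penttila \cite{Pe}. For general even $q$ the known results need an extra hypothesis; for instance, by Brown \cite{Br} an ovoid with a conic section is a quadric. The classification is Open Problem 2 in the survey of Hirschfeld and Thas \cite{HT}.

The question is basic for generalized quadrangles of order $(s,s^2)$. Every ovoid defines a translation generalized quadrangle of such an order, and the general one is defined by an egg, that is, an ovoid whose points have been replaced by subspaces. In \cite{T4} Thas proves that a regular line missing the translation point makes the egg good, provided the kernel has at least three elements. In the even case he then uses the regular line a second time, together with a theorem of Brown and Lavrauw \cite{BL}, to identify the quadrangle. What goodness alone implies in even characteristic has remained open; this is Open Problem 11 in \cite{HT}.

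In this paper we solve both problems. Every ovoid of $\PG(3,q)$, $q$ even, is an elliptic quadric or a Tits ovoid (Theorem \ref{main}), and every good egg in even characteristic arises from one of these by field reduction (Theorem \ref{eggs}). The proofs use no computer and no classification of ovals or of groups.

The proof of the first result has two parts. Let $q=2^n$. The tensor product of the $n$ Frobenius twists of $\GF(q)^4$ has dimension $q^2$, and an ovoid gives $q^2+1$ vectors spanning it. From this we derive in Section 3 that, for an ovoid which is not a quadric, the dual spread satisfies a polynomial equation of a very special shape. In Section 5 we differentiate this equation along the lines of the spread and obtain a second one. By the results of Section 4 the two equations must be proportional, and a comparison of their binary exponents produces a polarity.

Finally we mention where some of the ideas come from. Lemma \ref{sums} is the case of equality in the rank argument of Blokhuis and Moorhouse \cite{BM}; see also Bagchi and Sastry \cite{BS}. Conditions on binary exponents were used for ovals by Glynn \cite{Gl}. Playing a derivative against the Frobenius map is in the spirit of St\"ohr and Voloch \cite{SV}. The duality in Section 2.4 is the classical one, as used in \cite{Ti}.

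\section{Ovoids and the quadrangle $W(q)$}

\subsection{Definitions}
Let $q=2^n$ with $n\ge2$, let $F=\GF(q)$ and $V=F^4$, with standard basis $e_0,\dots,e_3$. An {\em ovoid} of $\PG(3,q)$ is a set of $q^2+1$ points, no three of which are collinear. Put
\[
Q(y)=y_0y_3+y_1y_2,\qquad B(y,z)=y_0z_3+y_3z_0+y_1z_2+y_2z_1 .
\]
The points of $\PG(3,q)$ and the totally isotropic lines of $B$ form the generalized quadrangle $W(q)$. An {\em ovoid of $W(q)$} is a set of points meeting each line of $W(q)$ once, and a {\em spread} is a set of lines of $W(q)$ partitioning the points. A {\em duality} interchanges points and lines and preserves incidence; a {\em polarity} is a duality of order $2$. An element is {\em absolute} if it is incident with its image. For generalized quadrangles we refer to Payne and Thas \cite{PT}.

We do not distinguish between a subspace of $V$ and the corresponding projective subspace. For a vector or a matrix $v$, we denote by $v^{[k]}$ the result of raising every entry to the power $2^k$.

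\subsection{Known results}
Every plane meets an ovoid in $1$ or $q+1$ points. For this and for the next two theorems see also Chapter 16 of \cite{Hi}.

\begin{theorem}[Segre \cite{Se59}, Thas \cite{T72}]\label{segre}
For $q$ even, every ovoid of $\PG(3,q)$ is projectively equivalent to an ovoid of $W(q)$, and every ovoid of $W(q)$ is an ovoid of $\PG(3,q)$.
\end{theorem}

\begin{theorem}[Tits \cite{Ti}]\label{tits}
The quadrangle $W(q)$ has a polarity if and only if $n$ is odd. In that case the absolute points of any polarity form an ovoid, which is projectively equivalent to
\[
\{(1,a,b,ab+a^{\sigma+2}+b^\sigma)\mid a,b\in F\}\cup\{(0,0,0,1)\},\qquad \sigma=\sqrt{2q}.
\]
The projectivities fixing this ovoid act transitively on it.
\end{theorem}

These are the {\em Tits ovoids}. The following observation is also well known.

\begin{lemma}\label{two}
Distinct ovoids $O,O'$ of $W(q)$ have at most $q(q-1)/2$ common points.
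\end{lemma}
\prf
A point $P\in O'\setminus O$ is on $q+1$ lines of $W(q)$, each meeting $O$ once, and on $q(q-1)/2$ secants of $O$. The former contain no point of $O\cap O'$, and each of the latter contains at most one. \eop

\subsection{Alternating matrices}
In this subsection the scalars are taken from any field of characteristic $2$. Let $J$ be the Gram matrix of $B$, so that $A^\dagger=JA^{T}J$ is the adjoint of a $4\times4$ matrix $A$. We call $A$ {\em alternating} if $B(Ay,y)=0$ for all $y$. Such a matrix is self-adjoint and has even rank. The alternating matrices which annihilate a given $2$-dimensional subspace form a $1$-dimensional space.

With $p_{ij}=y_iz_j+y_jz_i$, put $\pi(y,z)=(p_{01},p_{02},p_{13},p_{23})$, and let
\[
\gamma(v)=\begin{pmatrix}0&v_1&v_0&0\\ v_2&0&0&v_0\\ v_3&0&0&v_1\\ 0&v_3&v_2&0\end{pmatrix},
\qquad G(y)=Q(y)I+\gamma(y^{[1]}).
\]
Direct computation gives
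\begin{gather}
B(\gamma(v)y,z)=B(v,\pi(y,z)),\qquad \gamma(v)^2=Q(v)I, \label{gam}\\
\pi(y,\gamma(v)y)=G(y)v,\qquad G(y)^2=0. \label{Gy}
\end{gather}
In particular $\gamma(v)\gamma(v')+\gamma(v')\gamma(v)=B(v,v')I$. The $\gamma(e_i)$ generate the full matrix algebra, since the Clifford algebra of $Q$ is central simple of dimension $16$.

Let $C=\mathrm{diag}(1,0,0,1)$. Every alternating matrix is uniquely of the form $A=\gamma(v)+\mu I+\tau(A)C$, where
\[
\tau(A)=B(Ae_0,e_3)+B(Ae_1,e_2).
\]
If $\tau(A)=0$, then $A^2$ is a scalar matrix. As $C\gamma(v)+\gamma(v)C=\gamma(v)$, any alternating $M,Z$ with $\tau(Z)=0$ satisfy
\begin{equation}\label{anti}
MZ+ZM=\tau(M)Z+\mu I\quad\text{for some scalar }\mu .
\end{equation}

\subsection{The duality}
Let $0\ne y\in V$. The matrix $G(y)$ is nonzero and alternating, with square zero. So its image and its kernel are one and the same line $\cL(y)$ of $W(q)$. For a line $L=\langle y,z\rangle$ of $W(q)$ put $\pi(L)=\langle\pi(y,z)\rangle$.

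\begin{lemma}\label{dual}
We have $\cL(y)=\{\pi(y,z)\mid B(y,z)=0\}$ and $\pi(\cL(y))=\langle y^{[1]}\rangle$. The maps $\cL$ and $\pi$ form a duality of $W(q)$; that is, they are bijective, and $y\in L$ if and only if $\pi(L)\in\cL(y)$. In particular
\begin{equation}\label{sym}
v\in\cL(y)\iff y^{[1]}\in\cL(v).
\end{equation}
\end{lemma}
\prf
The space $\{\pi(y,z)\mid z\in y^\perp\}$ has dimension at most $2$, and contains $\cL(y)$ by (\ref{Gy}). So $\pi$ maps the lines on $y$ bijectively onto the points of $\cL(y)$. With $G=G(y)$ we have $G\gamma(v)G=B(v,y^{[1]})G$, so that (\ref{gam}) gives $\pi(Gz,Gz')=B(Gz,z')\,y^{[1]}$. Hence $\pi(\cL(y))=\langle y^{[1]}\rangle$. Since there are as many points as lines, $\cL$ and $\pi$ are bijective, and the rest follows. \eop

From now on $O$ is an ovoid of $W(q)$, and $\cS=\{\cL(P)\mid P\in O\}$ is the corresponding spread.

\section{Power sums on an ovoid}

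\subsection{The basic identity}
We fix a vector for each point of $O$, and regard polynomials in the coordinates $x_0,\dots,x_3$ as functions on these $q^2+1$ vectors. The sum of the values of such a function $\varphi$ is written $\sum_O\varphi$. For $X\in V$ let $b_X$ be the linear form $B(X,\cdot)$. For a quadratic form $f$ let $\varepsilon(f)$ be the sum of the coefficients of $x_0x_3$ and $x_1x_2$. Then $\varepsilon(\ell\, b_X)=\ell(X)$ for every linear form $\ell$. Put $c=x_0x_3$, so that $\varepsilon(c)=1$.

\begin{lemma}\label{sums}
\begin{itemize}
\item[(i)] For all quadratic forms $f_0,\dots,f_{n-1}$,
\[
\sum\nolimits_O\ \prod_{k=0}^{n-1}f_k^{2^k}=\prod_{k=0}^{n-1}\varepsilon(f_k)^{2^k}.
\]
\item[(ii)] If $\sum_O\varphi\prod_{k=0}^{n-1}\ell_k^{2^k}=0$ for all linear forms $\ell_k$, then $\varphi$ is constant on $O$.
\end{itemize}
\end{lemma}
\prf
The space $V^{\otimes n}$ has dimension $q^2$ and carries the nondegenerate form $\langle\ ,\ \rangle=B^{\otimes n}$. For $P\in O$ put $t_P=P\otimes P^{[1]}\otimes\dots\otimes P^{[n-1]}$. Then $\langle t_P,t_{P'}\rangle=B(P,P')^{q-1}$ is $0$ for $P=P'$ and $1$ otherwise. This Gram matrix has odd order $q^2+1$, so its kernel is spanned by the all-one vector. Hence the $t_P$ span $V^{\otimes n}$, and up to a scalar their only linear relation is $\sum t_P=0$. This proves (ii).

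It also shows that $\sum_P\langle t_P,t\rangle t_P=t$ for $t=t_{P'}$, and hence for all $t$. So $\sum_P\langle t_P,t\rangle\langle t_P,t'\rangle=\langle t,t'\rangle$. For pure tensors $t,t'$ this is (i) with every $f_k$ a product of two linear forms. Both sides of (i) are additive in each $f_k$. \eop

Let $\cA$ be the space spanned by the polynomials $\prod_{k=1}^{n-1}m_k^{2^k}$, with $m_k$ linear.

\begin{lemma}\label{reduce}
Let $\alpha=\prod_{k=2}^{n-1}\ell_k^{2^k}$, with $\ell_k$ linear. Then $Q\alpha$ agrees on $O$ with an element of $\cA$.
\end{lemma}
\prf
By Lemma \ref{sums}(i) the form $(g,g')\mapsto\sum_O cgg'$ is nondegenerate on $\cA$. So there is a $g\in\cA$ such that $\beta=Q\alpha+g$ satisfies $\sum_O c\beta g'=0$ for all $g'\in\cA$.

Let $f$ be a quadratic form with $\varepsilon(f)=0$. It is a linear combination of $Q$, the squares $x_i^2$, and $x_0x_1,x_0x_2,x_1x_3,x_2x_3$. We have
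\[
Q^2=x_0^2\cdot x_3^2+x_1^2\cdot x_2^2,\qquad Q\,x_0x_1=x_0^2\cdot x_1x_3+x_1^2\cdot x_0x_2,
\]
and similarly for the other three monomials. Hence $Qf=\sum_i x_i^2f_i$ with all $\varepsilon(f_i)=0$. For $g'=\prod_{k\ge1}m_k^{2^k}$, Lemma \ref{sums}(i) now gives
\[
\sum\nolimits_O fQ\alpha g'=\sum_i\sum\nolimits_O f_i\,(x_im_1)^2\prod_{k\ge2}(\ell_km_k)^{2^k}=0,
\]
and also $\sum_O fgg'=0$.

Consequently $\sum_O f\beta g'=0$ for every quadratic form $f$ and every $g'\in\cA$. By Lemma \ref{sums}(ii), $\ell\beta$ is constant on $O$ for each linear form $\ell$. As every plane meets $O$, the constant is $0$. So $\beta=0$ on $O$. \eop

\subsection{The sums $\Lambda$}
For a quartic form $f$, a linear form $m$ and quadratic forms $f_2,\dots,f_{n-1}$, put
\[
\Lambda(f,m;f_2,\dots,f_{n-1})=\sum\nolimits_O f\,m^2\prod_{k=2}^{n-1}f_k^{2^k}.
\]
This is additive in each argument. Let $\cQ$ be the space spanned by $Q$ and the squares $x_i^2$.

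\begin{lemma}\label{vanish}
If $f_k\in\cQ$ for some $k$, then $\Lambda(f,m;f_2,\dots,f_{n-1})=0$.
\end{lemma}
\prf
We use downward induction on $k$. It suffices to treat $f_k=\ell^2$ and $f_k=Q$.

Let $f_{n-1}=\ell^2$. Then $f_{n-1}^{2^{n-1}}=\ell$ on $O$. Each monomial of the quintic $f\ell$ has a repeated variable, so it can be written as $x_i^2x_jf_0$ with $f_0$ quadratic. It contributes a multiple of
\[
\sum\nolimits_O f_0\,(x_im)^2\Big(\prod_{r=2}^{n-2}f_r^{2^r}\Big)(x_j^2)^{2^{n-1}},
\]
which is $0$ by Lemma \ref{sums}(i), as $\varepsilon(x_j^2)=0$.

Let $f_k=\ell^2$ with $k<n-1$. Every cubic form is a sum of products $\ell'f'$ with $\ell'$ linear and $f'\in\cQ$; for instance $x_0x_1x_2=x_0Q+x_3x_0^2$. Writing $\ell f_{k+1}$ in this way, we get
\[
f_k^{2^k}f_{k+1}^{2^{k+1}}=(\ell f_{k+1})^{2^{k+1}}=\sum(\ell'^{\,2})^{2^k}f'^{\,2^{k+1}},
\]
and the case $k+1$ applies.

Finally let $f_k=Q$. We may assume that $f$ and the other $f_j$ are products of linear forms. Read the indices modulo $n$, and raise the identity of Lemma \ref{reduce} to the power $2^k$. This shows that, on $O$, any product $Q^{2^k}\prod_{j\ne k,k+1}\ell_j^{2^j}$ is a sum of products $\prod_{j\ne k}m_j^{2^j}$. For $j\ne k,k+1$ take for $\ell_j$ a linear factor of $f$, $m$ or $f_j$, according as $j=0$, $j=1$ or $j\ge2$. The substitution replaces each $\ell_j$ by $m_j$, and $Q^{2^k}$ by $m_{k+1}^{2^{k+1}}=(m_{k+1}^2)^{2^k}$. So we obtain sums $\Lambda$ in which $f_k$ is a square, and these are $0$. \eop

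\subsection{An equation for the spread}
{\bf Definition}. Let $T$ be a finite set of nonnegative integers. A polynomial in $y_0,\dots,y_3$ is {\em multilinear with levels $T$} if it is a linear combination of the monomials $\prod_{k\in T}y_{i_k}^{2^k}$. The same term is used for vectors and matrices of such polynomials. Note that distinct choices of the indices $i_k$ give distinct monomials.

\begin{proposition}\label{equation}
If $O$ is not an elliptic quadric, then there are a nonempty set $T\subseteq\{2,\dots,n-1\}$ and a nonzero vector $\hat u$, multilinear with levels $T$, such that
\begin{equation}\label{rel}
B(\hat u(y),\pi(L))=0\qquad\text{for all }L\in\cS\text{ and }y\in L .
\end{equation}
\end{proposition}
\prf
Let $P\in O$. By Lemma \ref{sums}(i), every $g\in\cA$ satisfies $g(P)=\sum_O cg\prod_{k\ge1}b_P^{2^k}$. Together with Lemma \ref{reduce} this gives, for all $X_2,\dots,X_{n-1}\in V$,
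\begin{equation}\label{eigen}
Q(P)\prod_{k=2}^{n-1}B(P,X_k)^{2^k}=\Lambda(Qc,\,b_P;\,b_Pb_{X_2},\dots,b_Pb_{X_{n-1}}).
\end{equation}
For $y\in V$ put $s_y=y_0x_2x_3+y_1x_1x_3+y_2x_0x_2+y_3x_0x_1$. Then
\[
b_Pb_X\equiv B(P,X)\,c+s_{\pi(P,X)}\pmod{\cQ}.
\]
For $T\subseteq\{2,\dots,n-1\}$ and vectors $Y_k$, $k\in T$, consider $\Lambda(Qc,b_X;f_2,\dots,f_{n-1})$ with $f_k=s_{Y_k}$ for $k\in T$ and $f_k=c$ otherwise. This is additive in $X$ and homogeneous of degree $2$. So it equals $B(u_T,X^{[1]})$ for a vector $u_T=u_T((Y_k)_{k\in T})$, which is a linear function of each $Y_k^{[k]}$. By Lemma \ref{vanish}, equation (\ref{eigen}) becomes
\begin{equation}\label{expand}
Q(P)\prod_{k=2}^{n-1}B(P,X_k)^{2^k}=\sum_T B\big(u_T((\pi(P,X_k))_{k\in T}),P^{[1]}\big)\prod_{k\notin T}B(P,X_k)^{2^k}.
\end{equation}

Suppose that $u_T=0$ for all nonempty $T$. Then $O$ lies on the nonsingular quadric $Q(x)=B(u_\emptyset,x^{[1]})$. Any line on this quadric is a line of $W(q)$, so a hyperbolic quadric could contain at most $q+1$ points of $O$. Hence the quadric is elliptic and equals $O$, a contradiction.

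So we can choose a nonempty $T$, maximal under inclusion, with $u_T\ne0$. In (\ref{expand}) take $B(P,X_k)=0$ for $k\in T$ and $B(P,X_k)=1$ for $k\notin T$. The left side vanishes, and on the right only the term of $T$ remains. By Lemma \ref{dual} the vectors $Y_k=\pi(P,X_k)$, $k\in T$, are arbitrary in $\cL(P)$, and $\pi(\cL(P))=\langle P^{[1]}\rangle$. So $\hat u(y)=u_T(y,\dots,y)$ satisfies (\ref{rel}). It is a nonzero polynomial vector, since its coefficients are those of $u_T$. \eop

\begin{remark}
For the ovoid displayed in Theorem \ref{tits}, equation (\ref{rel}) holds with $\hat u=y^{[(n+1)/2]}$.
\end{remark}

\section{Polynomial vectors along a spread}

\subsection{Weights}
Let $R=F[y_0,\dots,y_3]$, and let $y$ denote the vector of indeterminates unless it is said to be a point. The $2^k$-th powers in $R$ form the subring $R^{[k]}=F[y^{[k]}]$. The elements of $R^{[1]}$ have derivative zero. Two vectors, or two matrices, over $R$ are {\em parallel} if they are linearly dependent over the field of fractions. A vector or matrix is {\em primitive} if its entries have no common factor.

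The {\em weight at level $k$} of a monomial is the number of its four exponents in whose binary expansion $2^k$ occurs. The weight of a polynomial is the largest weight of its monomials. Multiplication by an element of $R^{[k+1]}$ does not increase the weight at level $k$.

\begin{lemma}\label{sep}
Let $f,g,f_0,\dots,f_3\in R$ and $w=y^{[k]}$.
\begin{itemize}
\item[(i)] If $f,g$ have weight at most $1$ at level $k$ and $f+Q(w)g=0$, then $f=g=0$.
\item[(ii)] If $\sum f_iw_i=0$ and all $f_i$ have degree less than $2^k$, then all $f_i=0$.
\item[(iii)] If $Q(w)g+\sum f_iw_i^2=0$ and $g,f_i$ have degree less than $2^{k+1}$, then $g$ and all $f_i$ are $0$.
\item[(iv)] If $\sum f_iy_i=0$ and all $f_i\in R^{[1]}$, then all $f_i=0$.
\end{itemize}
\end{lemma}
\prf
For (i) write $g=g_*+\sum w_ig_i$, where $g_*$ and the $g_i$ have weight $0$ at level $k$. The terms of $Q(w)g$ of weight at least $2$ are
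\[
Q(w)g_*+w_1w_2(w_0g_0+w_3g_3)+w_0w_3(w_1g_1+w_2g_2),
\]
and no cancellation is possible among them. In (ii) and (iv) different summands have no monomial in common. A polynomial of degree less than $2^{k+1}$ has weight at most $1$ at level $k$, so (iii) follows from (i) and (ii). \eop

\subsection{Direction fields}
Put
\[
H=B(y,y^{[n]})=y_0y_3^q+y_3y_0^q+y_1y_2^q+y_2y_1^q .
\]
The surface $H=0$ is nonsingular, so $H$ is irreducible, of degree $q+1$. We use the standard fact that the homogeneous ideal of the point set of $\PG(3,q)$ is generated by the polynomials $y_iy_j^q+y_jy_i^q$; see for instance \cite{MR}. For a line $L$ let $\overline L$ be its extension to the algebraic closure of $F$. A form of degree at most $q$ which vanishes on $L$ vanishes on $\overline L$.

\medskip
{\bf Definition}. A {\em direction field} of $\cS$ is a homogeneous vector $z\in R^4$ of degree at most $q-1$ such that $z(y)\in L$ whenever $y\in L\in\cS$.

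\medskip
For a direction field, $z(y)\in\overline L$ for all $y\in\overline L$. Also $B(y,z)=0$ in $R$, as this form has degree at most $q$ and vanishes on $V$.

\begin{lemma}\label{fields}
If $z$ and $z'$ are direction fields of $\cS$, then $H$ divides $B(z,z')$.
\end{lemma}
\prf
If all direction fields are parallel to $y$, then $B(z,z')=0$. Otherwise let $z_*$ be one of least degree which is not parallel to $y$.

The form $B(z,z_*)$ vanishes on $\overline L$ for each $L\in\cS$, and in particular on $\PG(3,q)$. Hence
\[
B(z,z_*)=B(Ay,y^{[n]})
\]
for an alternating matrix $A$ over $R$ which is zero or homogeneous of degree $\deg z+\deg z_*-q-1$. Let $L=\langle\xi,\xi'\rangle\in\cS$, with $\xi,\xi'\in V$, and substitute $y=s\xi+t\xi'$. We get
\[
(st^q+s^qt)\,B(A(y)\xi,\xi')=0
\]
identically in $s,t$. So $A(y)$ maps $L$ into $L^\perp=L$ for all $y\in L$. Hence $Ay$ is zero or a direction field of degree $\deg z+\deg z_*-q<\deg z_*$. By minimality $Ay=fy$ with $f\in R$, and so $B(z,z_*)=fH$. In the same way $H$ divides $B(z',z_*)$.

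Now pass to the field of fractions of $R/(H)$. The $2\times2$ minors of $y$ and $z_*$ are not all zero and have degree at most $q$, so $y$ and $z_*$ remain independent. They span a maximal totally isotropic subspace. The vectors $z,z'$ are orthogonal to it, hence contained in it. So $B(z,z')=0$ modulo $H$. \eop

\begin{lemma}\label{parallel}
Let $M,Z$ be homogeneous alternating matrices over $R^{[1]}$, of degree at most $q-2$ in $y$. Assume that $M$ has rank at most $2$, and that $Z\ne0$, $Z^2=0$, $\tau(Z)=0$. If $H$ divides $B(My,Zy)$, then $\tau(M)=0$ and $M$ is parallel to $Z$.
\end{lemma}
\prf
First we note that $H$ does not divide $B(Zy,y^{[n]})$. Otherwise $B(Zy+fy,y^{[n]})=0$ for some $f$, and $Zy=fy$ by Lemma \ref{sep}(ii). As $Z^2=0$ this gives $f=0$, and then $Z=0$ by Lemma \ref{sep}(iv).

Write $B(My,Zy)=gH$, so that $\deg g<q$. Apply the derivation $\sum v_i\,\partial/\partial y_i$, with $v\in R^4$. The entries of $M$, $Z$ and $y^{[n]}$ have derivative zero, so by (\ref{anti})
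\[
B\big((MZ+ZM)y,v\big)=B\big(\tau(M)Zy+\mu y,v\big)\equiv g\,B(v,y^{[n]})\pmod H .
\]
For $v=y^{[n]}$ we find that $H$ divides $\tau(M)B(Zy,y^{[n]})$. Hence $\tau(M)=0$, by its degree. For $v=Zy$ we then find that $H$ divides $g\,B(Zy,y^{[n]})$, so $g=0$. Thus $B(My,Zy)=0$. Differentiating this identity gives $(MZ+ZM)y=0$, and so $MZ=ZM$.

As $\tau(M)=0$ and $M$ is singular, $M^2=0$. Assume that $M$ is not parallel to $Z$. Then both matrices have rank $2$, each has its image equal to its kernel, and these two subspaces are different. Hence $E=MZ=ZM$ is nonzero, with image in their intersection. So $E$ is self-adjoint of rank $1$. If $p$ is a nonzero column of $E$, then $B(y,Ey)$ is a nonzero multiple of $B(y,p)^2$. But $B(y,Ey)=B(My,Zy)=0$, whereas $B(y,p)\ne0$ by Lemma \ref{sep}(iv). This is a contradiction. \eop

\section{Ovoids which are not quadrics}

\subsection{Introduction}
In this section $O$ is not an elliptic quadric, and $T$, $\hat u$ are as in Proposition \ref{equation}. So $n\ge3$, the entries of $\hat u$ are fourth powers, and $\deg\hat u\le q-4$. Let $h^4$ be a nonzero entry of $\hat u$. A line of $\cS$ is called {\em ordinary} if $h$ does not vanish on all of it.

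Since $\deg h\le q/4-1$, the polynomial $h$ has at most $(q/4-1)q^3$ zeros in $V$. Hence fewer than $q^2/4$ lines of $\cS$ are not ordinary, and more than $3q^2/4$ are ordinary. For each $L\in\cS$, equation (\ref{rel}) holds on $\overline L$. So every polynomial vector $u$ parallel to $\hat u$ satisfies
\begin{equation}\label{relu}
B(u(y),\pi(L))=0\qquad\text{for all ordinary $L$ and all }y\in\overline L .
\end{equation}
In particular no nonzero constant vector is parallel to $\hat u$, for otherwise more than $3q^2/4$ points of $O$ would be coplanar.

Let $a\in T$ be as large as possible such that some nonzero vector $u$, multilinear with levels $\{k\in T\mid k\ge a\}$, is parallel to $\hat u$. If $a=2$ we take $u=\hat u$. Write
\[
u=U^{[a]},\qquad U=Ny,
\]
where the matrix $N$ is multilinear with levels $\{k-a\mid k\in T,\ k>a\}$. These levels lie in $\{1,\dots,n-a-1\}$. So $N$ has its entries in $R^{[1]}$, it is the Jacobian matrix of $U$, and $d=\deg U\le2^{n-a}-1$.

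The rank of $N$ is at least $2$. For otherwise a nonzero column $U'$ of $N$ is parallel to $U$, and then $U'^{[a]}$ is either constant or contradicts the choice of $a$.

\subsection{The matrices $M$ and $Z$}
Put
\[
w=y^{[n-a]},\qquad M=N^\dagger G(w)N,\qquad Z=G(U^{[a-1]})=Q(U)^{2^{a-1}}I+\gamma(u).
\]
Both matrices are alternating. As $2\le a\le n-1$, their entries are in $R^{[1]}$. Further, $M$ has rank at most $2$, $Z\ne0$ and $Z^2=0$.

\begin{lemma}\label{MZ}
We have $\tau(M)=0$, and $M$ is parallel to $Z$.
\end{lemma}
\prf
Let $\hat Z=G(\hat U)$, where $\hat U^{[1]}=\hat u$. This matrix is parallel to $Z$, has its entries in $R^{[1]}$, and has degree at most $q-4$. It differs from $\gamma(\hat u)$ by a scalar matrix. So by (\ref{gam}) and (\ref{rel}), $\hat Zy$ is a direction field.

Let $L$ be an ordinary line, or any line of $\cS$ if $a=2$. Let $\pi(L)=\langle x\rangle$ and $x'=x^{[n-a]}$. Since $B(U,x')^{2^a}=B(u,x)$, the form $B(U,x')$ vanishes on $\overline L$. Differentiating along $L$ we obtain
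\[
B(N(y)z,x')=0\qquad\text{for all }y,z\in L .
\]
Fix $0\ne y\in L$. By Lemma \ref{dual} we have $x\in\cL(y)$, and so $x'\in\cL(w)$. The radical $\cL(w)$ of the alternating form $B(G(w)\,\cdot\,,\cdot)$ therefore has codimension $1$ in $x'^\perp$. So this form vanishes on $x'^\perp$, which contains $N(y)L$. It follows that $B(M(y)y,z)=0$ for all $z\in L$, that is, $M(y)y\in L$.

Now $\deg M=2(d-1)+2^{n-a+1}\le2^{n-a+2}-4$. If $a=2$, then $My$ is a direction field. If $a\ge3$, then $hMy$ has degree less than $3q/4$ and is a direction field. As $H$ does not divide $h$, in both cases Lemma \ref{fields} shows that $H$ divides $B(My,\hat Zy)$. Now apply Lemma \ref{parallel}. \eop

\begin{lemma}\label{conformal}
We have $M\ne0$, and $N^\dagger N=NN^\dagger=\kappa I$ with $0\ne\kappa\in R^{[1]}$.
\end{lemma}
\prf
We have
\begin{equation}\label{Mexp}
M=Q(w)\,N^\dagger N+\sum_i w_i^2\,N^\dagger\gamma(e_i)N ,
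\end{equation}
and the five matrices on the right have degree $2d-2<2^{n-a+1}$. So Lemma \ref{sep}(iii) applies to this expansion.

If $M=0$, then all five matrices are zero. For two independent columns $\xi,\xi'$ of $N$ we then have $B(\xi,\xi')=0$ and $\pi(\xi,\xi')=0$. With the relation $p_{01}p_{23}+p_{02}p_{13}+p_{03}p_{12}=0$ this makes all Pl\"ucker coordinates of $\xi,\xi'$ zero, which is absurd. So $M\ne0$.

From $\tau(M)=0$ we get $\tau(N^\dagger AN)=0$ for $A=I$ and $A=\gamma(e_i)$, that is,
\[
B(ANe_0,Ne_3)+B(ANe_1,Ne_2)=0 .
\]
By (\ref{gam}) this says that $Ne_0\wedge Ne_3+Ne_1\wedge Ne_2=\kappa\,(e_0\wedge e_3+e_1\wedge e_2)$ for some $\kappa$. In other words $NJN^T=\kappa J$, or $NN^\dagger=\kappa I$. Clearly $\kappa\in R^{[1]}$, and it remains to show that $\kappa\ne0$.

Assume $\kappa=0$. Then $N$ has rank $2$. For every constant alternating $A$, the matrix $N^\dagger AN$ annihilates the kernel of $N$. So it is parallel to $M$, and hence to $Z$. Write $U=gU_*$ with $U_*$ primitive of degree $d_*$, and put $Z_*=G(U_*^{[a-1]})$. This is a primitive matrix over $R^{[1]}$, parallel to $Z$.

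The vector $Z_*y$ is primitive as well. Indeed, suppose $Z_*y=pv$ with $p$ irreducible. Differentiation gives $Z_*e_i\equiv(\partial p/\partial y_i)\,v$ modulo $p$. So modulo $p$ the alternating matrix $Z_*$ has rank at most $1$, hence is zero, a contradiction.

The entries of $N^\dagger ANy$ are, in some order,
\[
B(AU,\partial U/\partial y_i)=g^2B(AU_*,\partial U_*/\partial y_i),\qquad i=0,\dots,3 .
\]
So $g^{-2}N^\dagger ANy$ is a polynomial vector of degree $2d_*-1$, and it is parallel to the primitive vector $Z_*y$ of larger degree $2^ad_*+1$. Hence it is zero. By Lemma \ref{sep}(iv), $N^\dagger AN=0$ for all constant alternating $A$. Then $M=0$ by (\ref{Mexp}), a contradiction. \eop

\subsection{Comparison of levels}

\begin{lemma}\label{levels}
We have $n=2a-1$, and $N$ is parallel to a matrix $N_0\in\mathrm{GL}(4,F)$.
\end{lemma}
\prf
As $M$ is parallel to $Z$ and $Z^2=0$, we have $MZ=0$. Since $N^\dagger$ is nonsingular,
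\begin{equation}\label{key}
\big(Q(w)I+\gamma(w^{[1]})\big)\,N\,Z=G(w)NZ=0 .
\end{equation}
By Lemma \ref{conformal}, $Q(U)=\kappa Q(y)+\sum y_i^2Q(Ne_i)$, where $\kappa$ and the last sum are in $R^{[1]}$. Hence, with $\zeta=y^{[a-1]}$,
\[
Z=Z_1+\nu Q(\zeta)I,
\]
where $\nu=\kappa^{2^{a-1}}\ne0$ and the entries of $Z_1$ belong to $R^{[a]}$. Recall that the entries of $N$ have weight at most $1$ at every level, and weight $0$ at the levels $n-a$ and higher.

Assume $n\ge2a$. Then $G(w)$ has its entries in $R^{[a]}$, and (\ref{key}) reads
\[
G(w)NZ_1+Q(\zeta)\,\nu G(w)N=0 .
\]
Lemma \ref{sep}(i) at level $a-1$ gives $G(w)N=0$, which is impossible.

Assume $n\le2a-2$. Then $Z$ has its entries in $R^{[a-1]}\subseteq R^{[n-a+1]}$. Lemma \ref{sep}(i) at level $n-a$, applied to (\ref{key}), gives $NZ=0$, which is impossible too.

So $n=2a-1$ and $w=\zeta$. Now (\ref{key}) reads
\[
\big(\gamma(w^{[1]})NZ_1+\nu Q(w)^2N\big)+Q(w)\big(NZ_1+\nu\gamma(w^{[1]})N\big)=0,
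\]
and both brackets have weight $0$ at level $a-1$. Hence $NZ_1=\nu\gamma(w^{[1]})N$. Write $N=\sum_\mu\mu N_\mu$, with constant matrices $N_\mu$ and distinct monomials $\mu$. The exponents of these monomials are less than $2^{a-1}$, so they are linearly independent over $R^{[a]}$. Therefore $N_\mu Z_1=\nu\gamma(w^{[1]})N_\mu$ for every $\mu$.

It follows that $N_\mu N^\dagger=\kappa N_\mu N^{-1}$ commutes with $\gamma(w^{[1]})=\sum y_i^{2^a}\gamma(e_i)$. Its degree is less than $2^a$, so by Lemma \ref{sep}(ii) it commutes with each $\gamma(e_i)$. Hence it is a scalar matrix, and $N$ is parallel to any nonzero $N_\mu$. \eop

\subsection{MAIN THEOREM}

\begin{theorem}\label{main}
Every ovoid of $\PG(3,q)$, with $q>2$ even, is an elliptic quadric or a Tits ovoid. In particular, if $q$ is a square, then every ovoid is an elliptic quadric.
\end{theorem}
\prf
By Theorem \ref{segre} we may assume that $O$ is an ovoid of $W(q)$. Suppose that it is not an elliptic quadric, and use the notation above. By Lemmas \ref{conformal} and \ref{levels}, $N_0$ preserves $B$ up to a scalar. So
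\[
\delta(y)=\cL\big((N_0y)^{[a-1]}\big),\qquad 0\ne y\in V,
\]
defines a duality of $W(q)$. As $M$ is parallel to $Z$ and $n-a=a-1$, the polynomial matrices $N_0^\dagger G(y^{[a-1]})N_0$ and $G((N_0y)^{[a-1]})$ are parallel. Neither vanishes at a point of $\PG(3,q)$. Comparing their kernels we get $\delta(y)=N_0^{-1}\cL(y^{[a-1]})$. By (\ref{sym}), and since $2a-1=n$,
\begin{align*}
y'\in\delta(y)&\iff N_0y'\in\cL(y^{[a-1]})\iff y^{[a]}\in\cL(N_0y')\\
&\iff y\in\cL\big((N_0y')^{[a-1]}\big)=\delta(y').
\end{align*}
Hence $\delta$ is a polarity.

The vector $(N_0y)^{[a]}$ is parallel to $\hat u$, and it spans the point $\pi(\delta(y))$. Let $L\in\cS$ be ordinary. By (\ref{relu}) the points $\pi(\delta(y))$ and $\pi(L)$ are collinear in $W(q)$ for all $y\in L$. So all the lines $\delta(y)$, $y\in L$, meet $L$. These are the $q+1$ lines of $W(q)$ on the point $\delta(L)$. A point outside $L$ is on only one line meeting $L$, so $\delta(L)\in L$. Thus every ordinary line is absolute.

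Transporting $\delta$ by the duality $\cL$, we obtain a polarity for which more than $3q^2/4$ points of $O$ are absolute. Its absolute points form a Tits ovoid $O'$ of $W(q)$, by Theorem \ref{tits}. By Lemma \ref{two} we conclude that $O=O'$. \eop

\section{Applications}

An ovoid $O$ of $\PG(3,s)$ defines an inversive plane, whose circles are the nontrivial plane sections of $O$, and a generalized quadrangle $T_3(O)$ of order $(s,s^2)$. A point $x$ of a quadrangle of order $(s,s^2)$ is {\em $3$-regular} if $|\{x,y,z\}^{\perp\perp}|=s+1$ whenever $x,y,z$ are pairwise noncollinear.

\begin{theorem}\label{appl}
\begin{itemize}
\item[(i)] Every inversive plane of even order is Miquelian or is the plane of a Tits ovoid.
\item[(ii)] For $q$ even, every spread of $W(q)$ is a regular spread or the spread of absolute lines of a polarity.
\item[(iii)] A generalized quadrangle of order $(s,s^2)$, $s>1$, with a $3$-regular point is isomorphic to $Q(5,s)$ or to $T_3(O)$ with $O$ a Tits ovoid.
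\end{itemize}
\end{theorem}
\prf
For order $2$ these statements are classical. By Dembowski \cite{De} every inversive plane of even order is the plane of an ovoid, which gives (i). For (ii), apply a duality of $W(q)$; elliptic quadrics correspond to regular spreads \cite{T72}. By 5.3.1 of \cite{PT} the quadrangle in (iii) is some $T_3(O)$, and this is $Q(5,s)$ if $O$ is an elliptic quadric. Now use Theorem \ref{main} for $s$ even, and \cite{Ba,Pa} for $s$ odd. \eop

An {\em egg} of $\PG(4m-1,q)$ is a set $\mathcal E$ of $q^{2m}+1$ subspaces of dimension $m-1$ such that any three span a $\PG(3m-1,q)$, and each lies in a $\PG(3m-1,q)$, its {\em tangent space}, which misses all the others. It is {\em good} at its element $\xi$ if the span of $\xi$ and any two other elements contains exactly $q^m+1$ elements. It is {\em elementary} if it arises from an ovoid of $\PG(3,q^m)$ by field reduction. Each egg defines a translation generalized quadrangle $T(\mathcal E)$; see \cite{PT,TTV}. Good eggs go back to Thas \cite{T94}. For $q$ even he showed that a good egg is elementary if all its pseudo-ovals through $\xi$ are elementary; see \cite{HT}.

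We need two known results. The first, due to Segre \cite{Se64}, concerns a partition of the nonzero vectors of $\GF(q)^{3m}$ by $m$-dimensional subspaces. If the span of any two members is a union of members, then the partition is the point set of $\PG(2,q^m)$ under field reduction. The second says that semifield flocks of even order are linear (Johnson \cite{Jo}; see also Cohen and Ganley \cite{CG}). Explicitly, let $X,D$ be additive maps of $\GF(s)$, $s$ even, such that the form $X(t)a^2+tab+D(t)b^2$ is anisotropic for all $t\ne0$. Then $X$ and $D$ are $\GF(s)$-linear.

\begin{theorem}\label{eggs}
Let $\mathcal E$ be a good egg of $\PG(4m-1,q)$, with $q$ even; $q=2$ is allowed. Then $\mathcal E$ is elementary. Hence $T(\mathcal E)$ is isomorphic to $Q(5,q^m)$ or to $T_3(O)$ with $O$ a Tits ovoid of $\PG(3,q^m)$.
\end{theorem}
\prf
The last statement follows from the first and Theorem \ref{main}. For the first we may assume $m\ge2$. Put $s=q^m$ and $E=\GF(s)$. Let $W$ be the underlying vector space, $\xi$ the good element and $\Theta$ its tangent space.

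{\em Coordinates}. The space $W/\xi$ is partitioned by $\Theta/\xi$ and the images of the other $s^2$ elements. Call the span of two images a {\em block}, and its intersection with $\Theta/\xi$ its {\em trace}. By goodness, a block is the union of its trace and $s$ images. Two distinct blocks share at least $s$ vectors, so they meet exactly in an image or exactly in a common trace. The traces of the blocks on any one image cover $\Theta/\xi$. Hence the images and the traces partition $W/\xi$, and the span of two of them is a block or $\Theta/\xi$. By Segre's result we may write $W=E\times E^2\times\xi$ in such a way that the elements of $\mathcal E\setminus\{\xi\}$ are
\[
\xi_u=\{(x,xu,A_ux)\mid x\in E\},\qquad u=(a,b)\in E^2,
\]
with $\GF(q)$-linear maps $A_u:E\to\xi$.

Let $\Tr$ be the trace from $E$ to $\GF(q)$. For $\lambda$ in the dual space of $\xi$, define $f_\lambda:E^2\to E$ by $\lambda(A_ux)=\Tr(xf_\lambda(u))$. Then $f_\lambda$ depends $\GF(q)$-linearly on $\lambda$. We regard it as a polynomial of degree less than $s$ in each of $a,b$. Changing the complement of $\xi$ in $W$, we may assume that no $f_\lambda$ has terms of degree at most $1$.

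For $\lambda\ne0$ the points $(1,u,f_\lambda(u))$ together with $(0,0,0,1)$ form an ovoid of $\PG(3,s)$. Indeed, suppose that $f_\lambda$ agrees with $l_0+l_1a+l_2b$ at three collinear points $u,u',u''$. Then $\xi_u,\xi_{u'},\xi_{u''}$ lie in the hyperplane $\lambda(z)=\Tr(l_0x+l_1y_1+l_2y_2)$, where $(x,y_1,y_2,z)$ is the general vector of $W$. These three elements span the preimage of a block, which contains $\xi$. So $\lambda=0$.

{\em The two types}. Let $\lambda\ne0$. If the ovoid is a quadric, then $f_\lambda$ is an anisotropic quadratic form. Otherwise it is a Tits ovoid, by Theorem \ref{main}. Let $\sigma=\sqrt{2s}$ and $g(a,b)=ab+a^{\sigma+2}+b^\sigma$. Up to terms of degree at most $1$ we have $g(a+a_0,b+b_0)=g(a,b+a_0^\sigma a)$. So by Theorem \ref{tits}
\[
f_\lambda=k\,(\alpha\beta+\alpha^{\sigma+2}+\beta^\sigma),
\]
with $k\ne0$ and $\alpha,\beta$ independent linear forms in $a,b$.

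The coefficients of $a^\sigma a^2$, $a^\sigma b^2$, $b^\sigma a^2$, $b^\sigma b^2$ form a $2\times2$ matrix, which has rank $0$ for the quadric type and rank $1$ for the Tits type. For the sum of two functions of Tits type with independent forms $\alpha$ it would have rank $2$. So we may assume that $\alpha$ is a multiple of $a$ for all $f_\lambda$ of Tits type. These functions then have a term $a^{\sigma+2}$ and no term $b^2$, while those of quadric type have a term $b^2$ and no term $a^{\sigma+2}$. A sum of one of each would have both terms. Hence all $f_\lambda$, $\lambda\ne0$, have the same type.

{\em Proportionality}. In the quadric case $f_\lambda=Xa^2+Yab+Db^2$, where $X,Y,D$ are additive in $\lambda$ and $Y$ is bijective. By Johnson's result $X$ and $D$ are constant multiples of $Y$.

In the Tits case $f_\lambda=Xa^2+Yab+Aa^{\sigma+2}+Ca^\sigma+Db^\sigma$, where the coefficients are additive in $\lambda$ and $A$ is bijective. With $\alpha=\alpha_1a$ and $\beta=\beta_1a+\beta_2b$ they are
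\[
X=k\alpha_1\beta_1,\quad Y=k\alpha_1\beta_2,\quad A=k\alpha_1^{\sigma+2},\quad C=k\beta_1^\sigma,\quad D=k\beta_2^\sigma .
\]
As $t^{\sigma^2}=t^2$ on $E$, it follows that
\[
A^\sigma D=AY^\sigma,\qquad Y^\sigma C=DX^\sigma .
\]
If additive maps $\varphi,\psi$ of $E$ satisfy $t^\sigma\varphi(t)=t\psi(t)$ for all $t$, then $\varphi(t)=et$ and $\psi(t)=et^\sigma$ for a constant $e$. For, when $\varphi,\psi$ are written as additive polynomials, $t^{\sigma+1}$ is the only monomial which can occur on both sides. Taking $t=A$, the first relation gives $D=eA$ and $Y^\sigma=eA^\sigma$, with $e\ne0$. The second then becomes $A^\sigma C=AX^\sigma$, so $C$ and $X$ are constant multiples of $A$ as well.

In both cases $f_\lambda=\rho(\lambda)f$ for a fixed function $f$ and a $\GF(q)$-linear bijection $\rho$ onto $E$. Identify $\xi$ with $E$ by means of $\lambda(z)=\Tr(\rho(\lambda)z)$. Then $A_ux=xf(u)$. So $\xi=E\,(0,0,0,1)$ and $\xi_u=E\,(1,u,f(u))$, and $\mathcal E$ is elementary. \eop

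\section{Eggs without a good element}
The good element is used only to attach ovoids of $\PG(3,q^m)$ to the egg. We have not been able to do without it. Whether every egg in even characteristic is elementary, which is Open Problem 7 in \cite{HT}, is therefore left open. By Theorem \ref{eggs} it is equivalent to the existence of one good element in every such egg.

\end{document}
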